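# A linear bound for the number of spherical metrics with four cone points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of conformal metrics of curvature 1 on the sphere with four prescribed cone points is at most an absolute constant times one plus the largest angle. The same holds on a torus with one cone point. The bound is uniform in the conformal structure, and its order of growth is optimal. For general angles and conformal structures only finiteness was known. We also show that $\Delta\phi+e^\phi=\rho\delta_0$ has at most $d^2$ solutions on every flat torus when $8\pi(d-1)<\rho<8\pi d$. This is sharp for $d\le2$.

## 1. Introduction

A *spherical metric* on a compact Riemann surface is a conformal metric of curvature 1 with finitely many cone points. Two such metrics are *equivalent* if their developing maps differ by a Möbius transformation. A class consists of a single metric unless the monodromy is coaxial.

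Eremenko [E2, Question 1] asks how many classes exist for prescribed points and angles. The basic cases have one accessory parameter: the sphere with four cone points, and the torus with one. On a torus, metrics with angle $2\pi\vartheta$ correspond to solutions of the mean field equation
$$\Delta\phi+e^\phi=\rho\,\delta_0,\qquad \rho=4\pi(\vartheta-1). \tag{MF}$$

**Previous results.** Eremenko [E1] proved finiteness in both basic cases, and noted that his proof "does not give any explicit upper estimate". Tan [T] recently proved finiteness on all compact surfaces. Bounds are known in special cases, chiefly the following.

- On the sphere, with angles $2\pi\alpha_i$, there is at most one metric if all $\alpha_i<1$ (Luo–Tian [LT]). If only $\alpha_4$ is an integer, there are at most $\alpha_4$ classes (Eremenko–Tarasov [ET]).
- On a torus there is exactly one metric for $1<\vartheta<3$ (Lin–Wang [LW2]). There are at most $d$ for $\vartheta=2d$ (Chai–Lin–Wang [CLW]).
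- For $\vartheta=2d+1$ there are at most $d$ classes (Lin–Wang [LW1] for $d=1$, Chen–Lin [CL] in general).
- On a *rectangular* torus there are exactly $d$ metrics for $2d-1<\vartheta<2d+1$ (Chen–Zhang [CZ]).

For a general torus and a general angle, [CZ] records finiteness as the best known result. We remove all restrictions on the angles and the conformal structure.

**Theorem 1.** *There is an absolute constant $K$ with the following properties.*

*(a) For any four points of the Riemann sphere and any $\alpha_1,\dots,\alpha_4>0$, there are at most $K(1+\max\alpha_i)$ classes of spherical metrics with angles $2\pi\alpha_i$ at these points.*

*(b) On any torus there are at most $K\vartheta$ classes of spherical metrics with a single cone point, at the origin, of angle $2\pi\vartheta$.*

Linear growth is optimal in both parts. The angles $\alpha=(\frac12,\frac12,\frac12,m)$ give $m$ metrics for generic points [ET], and rectangular tori give the lower bound in (b).

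**Theorem 2.** *Let $d\ge1$ be an integer and $8\pi(d-1)<\rho<8\pi d$. On every flat torus, (MF) has at most $d^2$ solutions.*

Some tori have four solutions for $\rho$ slightly above $8\pi$ [LW2]. So the maximal number of solutions in the range $8\pi<\rho<16\pi$ is exactly four.

We do not compute $K$, and we do not determine the exact maximum for $d\ge3$.

**Method.** The key idea is due to Lundberg, Rosen and Zhang [LRZ]. To count the real points of a complex curve $C$, they pass to the quotient by complex conjugation. The non-real intersections of $C$ with its conjugate become double points of a single sign. The Thom conjecture [KM] forces many such double points, which leaves few real points.

We apply this to the curve of monodromy representations in a cubic surface. Intersections of such holonomy varieties were studied by Baba [B]. Two new difficulties arise. The quotient is no longer $\mathbb{CP}^2$, so we prove a genus bound for it using a double cover (§3). The curve is transcendental and has infinitely many real points. We truncate it and close it up with each of the four unbounded real components in turn, in the spirit of Arnold's surfaces. Averaging the four resulting inequalities cancels the unwanted real points (§5).

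Constants written $c$, $c_0$, $c_1$ or hidden in $O(\cdot)$ are absolute.

## 2. The curve and the cubic surface

Write the sphere with four marked points as $\mathbb T/\pm$, where $\mathbb T=\mathbb C/(\mathbb Z+t\mathbb Z)$, $\operatorname{Im}t>0$, $|t|\ge1$ and $|\operatorname{Re}t|\le\frac12$. The marked points are the images of the half-periods $(h_1,\dots,h_4)=(0,\frac12,\frac{1+t}2,\frac t2)$. Put
$$\omega=(\omega_1,\omega_2,\omega_3)=(1,t,-1-t),\qquad \Theta=1+\max|\alpha_i|.$$
Let $\wp_0(z)=\sum_{n\in\mathbb Z}\pi^2/\sin^2\pi(z+nt)$, which differs from $\wp$ by a constant. Consider
$$y''=(B+q(z))\,y,\qquad q(z)=\sum_{i=1}^4(\alpha_i^2-\tfrac14)\,\wp_0(z-h_i). \tag{1}$$

This is the pull-back of a Heun equation on the sphere. The solutions of that equation are $(-\frac12)$-differentials with exponents $(1\pm\alpha_i)/2$. Its monodromy is generated by $M_1,\dots,M_4\in SL_2(\mathbb C)$, with product $I$ and traces $p_i=-2\cos\pi\alpha_i$.

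Let $\mathcal U$ be the set of $B$ for which this group is conjugate into $SU(2)$. Classes of metrics in Theorem 1(a) correspond to points of $\mathcal U$ [E1].

A class in Theorem 1(b) is determined by a value of $B$ in (1) with $\alpha=(\frac\vartheta2,\frac12,\frac12,\frac12)$. Its monodromy on the torus is relatively compact and has finite index in the monodromy on the sphere. Hence $B\in\mathcal U$. So Theorem 1 follows once we prove
$$\#\mathcal U=O(\Theta).$$

Let $x_j(B)$ be the trace of the monodromy of (1) along a straight period $\omega_j$ that avoids the half-periods. For suitable generators,
$$(x_1,x_2,x_3)=-(\operatorname{tr}M_1M_2,\ \operatorname{tr}M_2M_3,\ \operatorname{tr}M_1M_3).$$
The sign comes from the factor $\sqrt{\wp'}$ relating the two equations. By Fricke's relation (see [BG]), the entire map $x=(x_1,x_2,x_3)$ takes values in the real cubic surface $X=\{F=0\}$, where
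$$\begin{aligned}F={}&x_1^2+x_2^2+x_3^2-x_1x_2x_3+(p_1p_2+p_3p_4)x_1+(p_2p_3+p_1p_4)x_2\\&+(p_1p_3+p_2p_4)x_3+\textstyle\sum p_i^2+p_1p_2p_3p_4-4.\end{aligned}$$
Its coefficients are bounded by an absolute constant. Let $C=x(\mathbb C)$, and let $\sigma$ denote complex conjugation on $X$.

**Lemma 3.** *Suppose no $\alpha_i$ is an integer and the monodromy at $B$ is irreducible. Then $x'(B)\ne0$, and $x(\tilde B)\ne x(B)$ for $\tilde B\ne B$.*

*Proof.* This is a classical argument. The $p_i$ and $x_j$ generate the ring of invariants of the monodromy. If $x(\tilde B)=x(B)$, the two Heun equations therefore have bases of solutions $\mathbf w,\tilde{\mathbf w}$ with the same monodromy.

Then $\det(\mathbf w,\tilde{\mathbf w})$ is a single-valued vector field on the punctured sphere. At a puncture its possible exponents are $1$ and $1\pm\alpha_i$, and only the first is an integer. So it vanishes at four points, hence identically. The developing maps coincide, and taking Schwarzians gives $\tilde B=B$.

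If $x'(B)=0$, irreducibility lets us choose a basis $\mathbf w$ whose monodromy is stationary at $B$. The same argument with $\tilde{\mathbf w}=\partial_B\mathbf w$ shows that the Schwarzian is stationary, which is false. ∎

Put
$$(s_1,s_2,s_3,s_4)=(\alpha_1+\alpha_2,\ \alpha_1-\alpha_2,\ \alpha_3+\alpha_4,\ \alpha_3-\alpha_4),\qquad r_j=-2\cos\pi s_j,$$
$$\Pi_{12}=(x_1-r_1)(x_1-r_2),\qquad \Pi_{34}=(x_1-r_3)(x_1-r_4),\qquad \Pi=\Pi_{12}\Pi_{34}.$$
The fibres of $x_1\colon X\to\mathbb C$ are conics, with discriminant a constant multiple of $\Pi$. For $x_1\ne\pm2$, completing the square writes $F=0$ as
$$(4-x_1^2)(y_2^2-x_1y_2y_3+y_3^2)=\Pi, \tag{2}$$
where $(y_2,y_3)$ is $(x_2,x_3)$ minus the centre of the conic. Thus $X$ is smooth except possibly over multiple roots of $\Pi$, and $\Pi\ge0$ on $X(\mathbb R)$.

Reducible monodromy gives $\Pi_{12}=\Pi_{34}=0$. Unitary monodromy gives $\Pi_{12}\le0$ and $\Pi_{34}\le0$, by the triangle inequality in $SU(2)$.

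Call $\alpha$ *generic* if the $r_j$ are distinct and different from $\pm2$. For generic real $\alpha$ the following hold.

- The projective closure $\hat X$ is a smooth cubic, and $x$ is an injective immersion.
- The conic bundle $x_1\colon\hat X\to\mathbb P^1$ has five singular fibres. Over $r_j$ lie two conjugate lines $l_j^\pm$, which meet at a real point. Over $\infty$ lie two real lines.
- $X(\mathbb R)$ is the disjoint union of a sphere $S$ and four open discs $D_1,\dots,D_4$ [BG].
- A real point where $\Pi_{12}<0$ or $\Pi_{34}<0$ lies on $S$. Indeed, both factors are then $\le0$, and by (2) this condition defines a compact open subset of $X(\mathbb R)$.

## 3. A genus bound in the quotient

In this section $\alpha$ is generic. Let $\Sigma$ be a closed oriented surface immersed in an oriented 4-manifold, with $\delta_+$ positive and $\delta_-$ negative transverse double points. Its normal Euler number $e(\Sigma)$ satisfies
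$$[\Sigma]^2=e(\Sigma)+2\delta_+-2\delta_-. \tag{3}$$
For a surface with a normal line field along its boundary, $e\in\frac12\mathbb Z$ is the sum of the indices of a generic extension of that field. It does not depend on the orientation of the surface.

The quotient $Y=\hat X/\sigma$ is a smooth closed 4-manifold. **We give $Y$ the orientation opposite to the complex one.** Let $\mathrm{pr}\colon\hat X\to Y$ be the projection. Put $L_j=\mathrm{pr}(l_j^+)$ and $L=\bigcup L_j$.

The first assertion of the next lemma is the local computation of [LRZ].

**Lemma 4.** *Let $\Gamma\subset\hat X$ be an embedded oriented surface, transverse to $\sigma\Gamma$, which is a complex curve near $\Gamma\cap\sigma\Gamma$. Then $\mathrm{pr}|_\Gamma$ is an immersion with only positive double points. Moreover,*
$$e(\mathrm{pr}\,\Gamma)=-e(\Gamma)+\#\{\text{real points of }\Gamma\}.$$
*Near each real point, a small push-off of the real locus meets $\mathrm{pr}\,\Gamma$ in two points of the same sign.*

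*Proof.* A double point comes from a non-real point of $\Gamma\cap\sigma\Gamma$. The orientation that $\sigma$ transports to $\sigma\Gamma$ is opposite to its complex orientation. So the sign is negative for the complex orientation of $\hat X$, and positive in $Y$.

At a real point, let $a,b\in\mathbb R^2=\mathbb C$ be the real and imaginary parts of local coordinates. Then $(a,b)$ gives the reversed orientation, and $\mathrm{pr}$ is modelled on $(a,b)\mapsto(a,b^2)$. On a complex line transverse to $\mathbb R^2$, both $a$ and $b$ are coordinates, and they induce the same orientation.

Hence $\mathrm{pr}|_\Gamma$ is an immersion. On normal bundles it is multiplication by $2b$, which has a zero of index $+1$. The push-off $\{b^2=\eta\}$ meets the image at $b=\pm\sqrt\eta$, with equal signs. ∎

In place of the Thom conjecture we use the following theorem of Ozsváth and Szabó [OS, Theorems 1.1 and 1.2, Corollary 1.7]. There is a knot invariant $\tau$, additive under connected sum, which equals $\nu(\nu-1)/2$ on the positive torus knot $T_{\nu,\nu+1}$. If a knot bounds a smoothly embedded, rationally null-homologous surface of genus $g$ in a compact oriented 4-manifold with boundary $S^3$ and $b_1=b_2^+=0$, then $\tau\le g$.

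**Lemma 5.** *Let $W$ be a closed connected oriented 4-manifold containing $b_2(W)$ disjoint embedded spheres $E_j$ of square $+1$. Let $\Sigma$ be a closed connected immersed surface of genus $g$, as in (3). Suppose it meets $\bigcup E_j$ transversely in $I$ points, none of them a double point. Then*
$$e(\Sigma)\le2g+2\delta_-+3I.$$

*Proof.* Put $\nu_j=|\Sigma\cdot E_j|$, so that $[\Sigma]^2=\sum\nu_j^2$. If all $\nu_j$ vanish, the claim follows from (3). Otherwise, perform surgery on loops that miss all the surfaces, making $b_1=0$ without changing $b_2$.

Remove pairs of oppositely signed intersections by tubing $\Sigma$ along arcs in the $E_j$. This adds $(I-\sum\nu_j)/2$ to the genus.

Delete tubular neighbourhoods of the $E_j$. What remains has $b_2=0$, and its boundary components are 3-spheres. The surface meets them in positive torus links $T_{\nu_j,\nu_j}$, just as $\nu_j$ complex lines meet the boundary of a large ball in $\mathbb C^2$.

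Where $\nu_j=0$, fill in a ball. Elsewhere attach $\nu_j-1$ bands to obtain $T_{\nu_j,\nu_j+1}$, which adds $\nu_j-1$ to the genus. Join the boundary spheres by drilling along arcs in the surface. The boundary is now the connected sum of these knots.

Smooth the positive double points, which adds $\delta_+$ to the genus. Remove each negative double point by a connected sum with $\overline{\mathbb{CP}}{}^2$. The two sheets meet the exceptional sphere with opposite signs, so the surface remains rationally null-homologous. The theorem above gives
$$\sum\nu_j(\nu_j-1)\le 2g+\Big(I-\sum\nu_j\Big)+2\sum\nu_j+2\delta_+ .$$
Thus $[\Sigma]^2\le2g+2\delta_++3I$. Now apply (3). ∎

**Proposition 6.** *Every $\beta\in H_2(Y)$ satisfies*
$$\beta^2=\tfrac12\sum_j(\beta\cdot L_j)^2. \tag{4}$$
*Let $\Sigma\subset Y$ be an immersed sphere, as in (3), meeting $L$ transversely in $I$ points, none of them a real point or a double point. Then*
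$$e(\Sigma)\le2\delta_-+2I. \tag{5}$$

*Proof.* Pull the conic bundle back to the real elliptic curve $w^2=\Pi(x_1)$, and resolve the four nodes. This gives a real ruled surface $\tilde X$. Its fibre over $r_j$ is a reduced chain: the lifts of $l_j^\pm$ are disjoint $(-1)$-curves, joined by a real $(-2)$-curve.

Let $W=\tilde X/\sigma$, with the reversed orientation. The images $E_j$ of the lifted lines are four disjoint spheres of square $+1$.

The space $H_2(\tilde X;\mathbb Q)$ is spanned by a real multisection and the components of fibres. For a complex curve $G$ we have $\sigma_*[G]=-[\sigma G]$. So the invariant subspace, which is $H_2(W;\mathbb Q)$, is spanned by the classes $[G]-[\sigma G]$ of fibre components. These vanish for smooth fibres and for real components. The components over $x_1=\infty$ are real, because $\Pi$ is monic. Hence $b_2(W)=4$.

Since $\Pi\ge0$ on the real locus, real points off the lines $l_j^\pm$ have only real preimages. So $W\to Y$ is an unbranched double cover over $Y\setminus L$. Near a non-real point of $L$ it is the standard branched double cover.

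A surface $\Sigma$ in general position therefore lifts to an immersed surface $\tilde\Sigma$. The numbers $e$ and $\delta_\pm$ are doubled, and $\tilde\Sigma$ meets $E_j$ exactly as $\Sigma$ meets $L_j$. This gives (4).

If $I=0$, then (5) follows from (3) and (4). If $I>0$, then $\tilde\Sigma$ is connected of genus $I/2-1$, and Lemma 5 gives $2e(\Sigma)\le I-2+4\delta_-+3I$. ∎

## 4. The curve near infinity

Here $\alpha$ need not be generic. All estimates are uniform in $t$. Write $B=k^2$. We begin with a Liouville–Green estimate, which also holds for complex $\alpha$.

**Lemma 7.** *For $|k|\ge c_0\Theta$ there are odd holomorphic functions $Z_j(k)$, with $Z_1+Z_2+Z_3=0$, such that*
$$Z_j=\omega_jk+O(\Theta^2/|k|),\qquad x_j=2\cosh Z_j+O\big(\Theta^2|k|^{-2}e^{|\operatorname{Re}Z_j|}\big). \tag{6}$$

*Proof.* At distance at least $\frac1{16}$ from the half-periods,
$$|q|+|q'|=O\big(\Theta^2e^{-\operatorname{dist}(\operatorname{Im}z,\ \frac12(\operatorname{Im}t)\mathbb Z)}\big). \tag{7}$$
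In that region define $\mu=k\sqrt{1+q/k^2}$. It is periodic, and it is even about every half-period, so it has no residues. Hence $Z_j=\int_z^{z+\omega_j}\mu\,dz$ is independent of the path, and $\sum Z_j=0$.

The lines of direction $\omega_j$ through half-periods are spaced $\operatorname{Im}t/(2|\omega_j|)\ge\frac14$ apart. Take a segment $[z_0,z_0+\omega_j]$ midway between two of them. By (7), the integral of $|q|+|q'|$ along it is $O(\Theta^2)$. This gives the first estimate.

On the $\frac1{16}$-neighbourhood of the segment, the map $z\mapsto z_0+k^{-1}\int_{z_0}^z\mu\,dz$ is $O(\Theta^2/|k|^2)$-close to the identity in $C^1$. So there is a path from $z_0$ to $z_0+\omega_j$, $C^1$-close to the segment, along which $\int\mu\,dz$ moves in a straight line.

The functions $w_\pm=\mu^{1/2}y\pm\mu^{-1/2}y'$ satisfy
$$w_\pm'=\pm\mu w_\pm+\frac{\mu'}{2\mu}\,w_\mp .$$
Along the path, $\int|\mu'/\mu|\,|dz|=O(\Theta^2/|k|^2)$. By Picard iteration the transfer matrix is $\operatorname{diag}(e^{Z_j},e^{-Z_j})$, up to the error stated in (6). Take the trace. ∎

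Next we describe the end of $X$. Write $\xi=v+iu$ for a point of the plane $\{\xi_1+\xi_2+\xi_3=0\}\subset\mathbb C^3$. The formulas $x_j=2\cosh\xi_j$ identify this plane, modulo $2\pi i\mathbb Z^2$ and $\pm1$, with the Cayley cubic
$$X_0=\{x_1^2+x_2^2+x_3^2-x_1x_2x_3=4\}.$$
Conjugation acts by $u\mapsto-u$. Two of the three numbers $|v_j|$ are always at least $\|v\|/3$.

**Lemma 8.** *There is an absolute constant $\kappa$, and a $\sigma$-equivariant diffeomorphism from the complement of a uniformly bounded compact subset of $X$ onto $\{\|v\|>\kappa\}\subset X_0$, with the following property. In the resulting local coordinates $\xi$ on $X$,*
$$x_j=2\cosh\xi_j+O\big(e^{|v_j|-c\|v\|}\big)\quad\text{in }C^1. \tag{8}$$

*Proof.* Consider the region of $X$ where $|x|$ is large and $|x_1|<4\min(|x_2|,|x_3|)$. The equation $F=0$ gives $|x_2|,|x_3|\ge c|x|^{1/2}$ there. Also $F_{x_1}=-x_2x_3(1+o(1))$, so $\log x_2$ and $\log x_3$ are local coordinates.

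The equations of $X$ and $X_0$ differ by $O(|x|)$. Keeping $x_2,x_3$ fixed and moving $x_1$ by $O(|x|^{-1/2})$ therefore defines a local biholomorphism $\Psi_1$ to $X_0$. The same construction gives its inverse. Define $\Psi_2$ and $\Psi_3$ likewise.

Shrink the three regions by replacing 4 with 2. They still cover the end. By Cauchy's estimates, each $\Psi_j$ satisfies (8), and on overlaps the maps differ by $O(|x|^{-1/2})$ in $C^1$ in the coordinates $\xi$.

Average the maps in these affine coordinates, using a fixed partition of unity that depends only on the ratios $|x_i/x_j|$. The result is an equivariant proper local diffeomorphism satisfying (8). It is one-to-one over the region where only $\Psi_1$ is used. So it is a covering of degree one. ∎

Fix a small absolute $\varepsilon>0$. Enlarge $c_0$ so that $\Theta^2/|k|^2\le\varepsilon$ for $|k|\ge R:=c_0\Theta$. Put
$$V_0=c_1R|t|,$$
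with $c_1$ a large absolute constant. Then all errors of the form $|t|e^{-cV_0}$ are below $\varepsilon$. For $V\ge V_0$, let $G_V$ be the set of $B$ with $x(B)\notin\{\|v\|>V\}$, and put $C_V=x(G_V)$.

**Lemma 9.**

*(a) The part of $C$ in $\{\|v\|\ge V_0\}$ is the graph $u=f(v)$ of an odd function, parametrized injectively by $B$. On it,*
$$\xi=Z(k)+O(\varepsilon),\qquad d\xi=\omega\,dk+O(\varepsilon|dk|), \tag{9}$$
*and $\xi-\omega k\to0$ as $k\to\infty$. Each $G_V$ is a closed disc.*

*(b) For $r\in[-2,2]$, the function $x_1-r$ has $O(V/|t|)$ zeros in $G_V$, counted with multiplicity.*

*(c) The set of pairs $(B,\tilde B)$ with $x(B)=\sigma x(\tilde B)$ is discrete.*

*Proof.* We have $c|k|\le\|\operatorname{Re}\omega k\|\le3|t||k|$. By (6) and the maximum principle,
$$\log|x_j|\le O\big(|\omega_j|\max(|k|,R)\big). \tag{10}$$

(a) If $\|\operatorname{Re}\omega k\|\le V_0/4$, then (6) and (10) give $|x_j|\le e^{V_0/2}$ for all $j$. So the point is not in $\{\|v\|\ge V_0\}$.

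Suppose $\|\operatorname{Re}\omega k\|\ge V_0/4$. Comparing (6) and (8) gives $|v_j|=|\operatorname{Re}Z_j|+O(1)$ for all $j$. For the two indices with largest $|\operatorname{Re}Z_j|$, it also gives $\xi_j=\pm Z_j+O(\varepsilon)$ modulo $2\pi i$. The two signs agree, since otherwise the estimate for the third $|v_j|$ would fail. So there is a unique lift $\xi=Z+O(\varepsilon)$. It is odd in $k$, and its error tends to zero as $k\to\infty$.

For the same two indices, Cauchy's estimate on the unit disc about $k$ gives $(\log x_j)'=\pm\omega_j+O(\varepsilon)$. Passing to $d\xi_j$ by (8) adds an error $O(|t|e^{-cV_0})$. This proves (9).

As a function of $\operatorname{Re}\omega k$, the vector $v$ thus differs from the identity map by $O(R)$, and its derivative differs by $O(\varepsilon)$. So it is injective, and its image contains $\{\|v\|\ge V_0\}$.

(b) In $G_V$ we have $\|\operatorname{Re}\omega k\|\le2V$. At a zero of $x_1-r$, (6) gives $|\operatorname{Re}k|=O(R)$. Hence these zeros satisfy $|k|\le R'$, for some $R'\ge R$ with $R'=O(V/|t|)$. Apply Jensen's formula centred at $B=R'^2$, where $|x_1|>3$, and use (10) with $\omega_1=1$.

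(c) This set is analytic in $B$ and the conjugate of $\tilde B$. Far out, $C$ and $\sigma C$ are the graphs of $f$ and $-f$, and $df$ is invertible by (9). So all points of the set outside a compact set are isolated. An analytic subset of $\mathbb C^2$ has no bounded component of positive dimension. ∎

## 5. Proof of Theorem 1

### Step 1. Passing to generic angles

Unitary monodromy has $|x_j|\le2$, so $\mathcal U\subset G_{V_0}$. By Lemma 9(c), $\mathcal U$ is finite. Let $\mathcal U'$ consist of those $B\in\mathcal U$ for which $x_1(B)$ is not a multiple root of $\Pi$. By Lemma 9(b),
$$\#\mathcal U\le\#\mathcal U'+O(\Theta). \tag{11}$$

Let $B\in\mathcal U'$. The monodromy is irreducible, and one of $\Pi_{12},\Pi_{34}$ is negative. No $\alpha_i$ is an integer: otherwise $\Pi_{12}$ or $\Pi_{34}$ would be a square, and $x_1(B)$ would be its double root. By Lemma 3, the points $x(B)$ with $B\in\mathcal U'$ are distinct smooth real points of both $X$ and $C$.

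Around each of them choose a small ball, with holomorphic coordinates compatible with $\sigma$. Choose it so that, in the closed ball, $C$ meets $\sigma C$ and the fibres $x_1=r_j$ at most at the centre.

Now replace $\alpha$ by any sufficiently close generic value. The new curve passes near each centre. In the outer half of each ball it still misses $\sigma C$ and the singular fibres. A small translation, cut off in the outer half, makes it pass through a real point. That point lies on $S$, because $\Pi_{12}$ or $\Pi_{34}$ is negative there. We keep the name $C$ for the modified curve.

### Step 2. Truncation and general position

The end of $X/\sigma$ is a product $P\times\mathcal B$. Here $\mathcal B=\{\|v\|>\kappa\}/\pm$, and
$$P=(\mathbb R^2/2\pi\mathbb Z^2)/\pm$$
is the sphere with coordinate $u$. It has four *corners* $e_1,\dots,e_4$, the images of the points of order at most two. Number them so that the end of $D_i$ is $\{e_i\}\times\mathcal B$.

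Let $\gamma_V\subset\mathcal B$ be the circle $\|v\|=V$, and let $o$ be its unique point with $v_1=0$. By (9), $u_1$ runs through a full period along the ray $v_1=0$ as $\|v\|$ goes from $V_0$ to $2V_0$. So we can choose $V\in[V_0,2V_0]$ with three properties:

- at $U=f(o)\in P$, the number $2\cos u_1$ is at distance more than $\frac13$ from all $r_j$ and from $\pm2$;
- the loop $f|_{\gamma_V}$ avoids the corners;
- the real points of the lines $l_j^\pm$ do not lie over $\gamma_{2V}$.

Label the lines so that $l_j^\pm$ is given by
$$x_1=r_j,\qquad x_2=-e^{\pm i\pi s_j}x_3+\lambda_j^\pm .$$
The constants $\lambda_j^\pm$ are conjugate and have bounded product, so they are $O(1)$. Choose the sign of $\xi$ so that $v_2<0$. By (8),
$$l_j^\pm\ \text{ is }O(e^{-c\|v\|})\text{-close in }C^1\text{ to }\ \{\xi_1\equiv i\pi(1\pm s_j)\bmod 2\pi i\}. \tag{12}$$

Hence over $V\le\|v\|\le2V$ the set $L$ only involves directions in an arc $J\ni o$ of $\gamma_V$ of length $O(e^{-cV})$. Since $|df|=O(|t|)$, the image $f(J)$ lies in a tiny neighbourhood of $U$. That neighbourhood is far from the values of $u_1$ in (12). In particular, $\partial C_V$ misses the lines.

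The disc $C_V$ meets $\sigma C_V$ and the lines in finitely many interior points, and it is holomorphic near them. In small balls about these points, move $C_V$ by complex affine maps close to the identity, cut off as in Step 1. First use maps that fix each real point and make the tangent line there non-real. These real points are then transverse, so they persist. Then use generic maps.

Affine maps move two distinct points independently. By parametric transversality we obtain an embedded disc, still called $C_V$, with these properties:

- it satisfies the hypotheses of Lemma 4;
- it meets the lines transversely, at non-real points;
- it has $N\ge\#\mathcal U'$ points on $S$.

Its intersections with the lines remain positive. By Lemma 9(b) they number $O(V/|t|)=O(\Theta)$.

### Step 3. Four immersed spheres

We contract the loop $f|_{\gamma_V}$ to the constant loop $U$, keeping $J$ near $U$. The group $\pi_1(P\setminus\{e_1,\dots,e_4\},U)$ is generated by four meridians with product 1. So it is generated *as a monoid* by the meridians of either orientation. We may therefore choose the homotopy so that it crosses the corners transversely, always with one prescribed sign.

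Let $\mathcal A$ be the graph of this homotopy over $V\le\|v\|\le2V$, joined smoothly to $\mathrm{pr}\,C_V$. It is an embedded annulus disjoint from $L$. Orient each $D_i$ so that its end and $\mathcal A$ induce the same orientation on $\mathcal B$. Prescribe the sign above so that all intersections of $\mathcal A$ with each $D_i$ are positive in $Y$. Let $a_i$ be their number.

Put $\Sigma=\mathrm{pr}\,C_V\cup\mathcal A$. This is an immersed disc with, say, $\delta$ double points, all positive. By Lemma 4, each point of $C_V\cap D_i$ contributes $+2$ or $-2$ to $\Sigma\cdot D_i$. Let $m_i^+$ and $m_i^-$ count the two kinds of points.

Let $\beta_i\subset P$ be a straight segment from $U$ to $e_i$, along which $u_1$ stays in $[0,\pi]$ and $u_2$ changes by at most $\pi$. Let $D_i'$ be $D_i$ truncated at $\|v\|=2V$. Define
$$\Sigma_i=\Sigma\ \cup\ (\beta_i\times\gamma_{2V})\ \cup\ (-D_i').$$
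Round the edges, and push $D_i'$ slightly off its tangencies with $\Sigma$ and $L$. Then $\Sigma_i$ is an immersed oriented sphere with
$$\delta_-(\Sigma_i)=2m_i^++a_i,\qquad \delta_+(\Sigma_i)=\delta+2m_i^-. \tag{13}$$

Along $\beta_i$ the coordinate $u_1$ changes by at least $\frac12$. So by (12) the annulus $\beta_i\times\gamma_{2V}$ meets $L$ transversely in at most eight points. The disc $D_i'$ adds at most two points for each $L_j$. Therefore
$$\#(\Sigma_i\cap L)=O(\Theta). \tag{14}$$

### Step 4. The normal Euler number

Use the line field spanned by $\partial_{u_1}$, in the coordinates $(u_1,u_2)$. It is transverse to every graph over $v$. We add up the contributions of the pieces of $\Sigma_i$.

*The disc $\mathrm{pr}\,C_V$.* The form $\Omega=dx_2\wedge dx_3/F_{x_1}$ extends to a nowhere vanishing holomorphic form on $X$. By (8) it equals $\pm d\xi_1\wedge d\xi_2$ on the end, up to an error $O(e^{-c\|v\|})$.

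Before the isotopies of Steps 1 and 2, which do not affect $e$, the normal bundle of $C$ is trivialized by $\Omega(\partial_B,\cdot)$. By (9),
$$\Omega(\partial_B,\partial_{u_1})=\pm\frac{it}{2k}\,(1+O(\varepsilon)).$$
Its argument changes by $-\pi$ along $\partial G_V$, so $e(C_V)=-\frac12$. By Lemma 4, $\mathrm{pr}\,C_V$ contributes $\frac12+N+\sum_h(m_h^++m_h^-)$.

*The annulus $\mathcal A$.* Its normal bundle is the pull-back of $TP$. The line field has index $+\frac12$ at each corner, and all crossings are positive. So $\mathcal A$ contributes $\frac12\sum_h a_h$. On its outer boundary the line field is constant.

*The annulus $\beta_i\times\gamma_{2V}$.* The normal to $\beta_i$ in $P$ is a nowhere vanishing normal field, and it is constant on both boundary circles. The contribution is $0$.

*The disc $D_i'$.* Its normal bundle in $X$ is $\sqrt{-1}\,TD_i$, so its normal bundle in $Y$ is $(TD_i)^{\otimes2}$. A constant vector of $T_{e_i}P$ corresponds to a constant line field in the $v$-plane. On the circle $\{\|v\|=2V\}/\pm$ such a field has index $\frac12$. The contribution is $1$.

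In total, for each $i$,
$$e(\Sigma_i)=\tfrac32+N+\sum_h(m_h^++m_h^-)+\tfrac12\sum_h a_h. \tag{15}$$

### Step 5. Averaging

By (5), (13) and (14),
$$e(\Sigma_i)\le4m_i^++2a_i+O(\Theta)\qquad(i=1,\dots,4).$$
The average of the right side over $i$ is $\sum m_h^++\frac12\sum a_h+O(\Theta)$. Both sums also appear in (15), so they cancel. What remains is
$$N+\sum_h m_h^-=O(\Theta).$$
Since $\#\mathcal U'\le N$, (11) gives $\#\mathcal U=O(\Theta)$. ∎

## 6. Proof of Theorem 2

Here $2d-1<\vartheta<2d+1$. The monodromy on the torus is not coaxial, since $\vartheta$ is not an odd integer. So the number of solutions is at most $\#\mathcal U$. For $\vartheta=2d$ there are at most $d$ solutions [CLW], so assume $\vartheta\ne2d$.

Then $s=(\frac{\vartheta+1}2,\frac{\vartheta-1}2,1,0)$. The roots $r_j$ are distinct, so $\mathcal U'=\mathcal U$. In Step 1 choose the nearby generic $\alpha$ so that
$$d<s_1<d+1,\qquad d-1<s_2<d,\qquad 0<s_3,s_4<1 .$$
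Then $r_3$ is near $2$, $r_4$ is near $-2$, and $r_1,r_2$ lie between them.

Run Steps 2–4 with $V$ very large. This is allowed because the upper bound on $V$ was used only for (14). Averaging (3) over $i$, and using (4), (13) and (15), gives
$$\tfrac32+N+2\delta+2\sum_h m_h^-=\tfrac18\sum_{i,j}(\Sigma_i\cdot L_j)^2. \tag{16}$$
We now compute the right side.

**Intersections of $C$ with the lines.** Take $\operatorname{Im}k>0$. For large $k$ with $x_1$ bounded, (6) gives $x_1=2\cosh k+o(1)$ and $x_2/x_3=e^k+o(1)$. So the distant intersections of $C$ with $l_j^\pm$ are simple, and they occur at
$$k=i\pi(2m+1\pm s_j)+o(1),\qquad m\to+\infty .$$
Count with multiplicity all intersections with $l_j^\pm$, up to and including the one labelled $m$. The result is $m+c_j^\pm$ for some integer $c_j^\pm$.

We claim that $c_j^+=c_j^-$. These definitions make sense for generic complex $\alpha$. Such $\alpha$ form a connected set, the complement of a locally finite union of complex hyperplanes. On this set $X$ is smooth and (6) holds locally uniformly, so $c_j^+$ is constant. Replacing $\alpha$ by $-\alpha$ preserves $X$ and $C$ and exchanges $l_j^+$ with $l_j^-$. This proves the claim.

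**Intersections of $\Sigma_i\setminus D_i'$ with $L_j$.** Follow the real-valued lift of $u_1$ along the ray $v_1=0$ in $C_V$, and then along $\beta_i$. It ends at a value $\pi n_i$ with $n_i\in\mathbb Z$. Two of the $n_i$ are even and two are odd.

By (12), the lifted annulus $\beta_i\times\gamma_{2V}$ crosses $l_j^\pm$ when $u_1/\pi$ passes $2m+1\pm s_j$. The crossing is positive if $u_1$ increases, as it does on $C$, and negative otherwise. So the total intersection number with $l_j^\pm$ is
$$c_j^\pm+\max\{m:\ 2m+1\pm s_j<n_i\}.$$

The two lines project to $L_j$ with opposite orientations. Up to sign, the contribution to $\Sigma_i\cdot L_j$ is therefore the number of odd integers in $(n_i-s_j,\,n_i+s_j)$. This is whichever of $\lfloor s_j\rfloor$ and $\lceil s_j\rceil$ has the parity of $n_i$.

**Intersections of $D_i'$ with $L_j$.** The real locus lies over $\{\Pi\ge0\}$. So $S$ lies over the interval between $r_1$ and $r_2$. The discs with $n_i$ even lie over $x_1\ge r_3$, and those with $n_i$ odd lie over $x_1\le r_4$.

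Hence the real points of $L_1$ and $L_2$ lie on $S$. The real point of $L_3$ adds $\pm2$ to $\Sigma_i\cdot L_3$ for one $i$ with $n_i$ even. The real point of $L_4$ adds $\pm2$ to $\Sigma_i\cdot L_4$ for one $i$ with $n_i$ odd.

We obtain the following absolute values of $\Sigma_i\cdot L_j$.

| $j$ | values for the four $i$ | sum of squares |
|---|---|---|
| 1 | $d,\ d,\ d+1,\ d+1$ | $4d^2+4d+2$ |
| 2 | $d,\ d,\ d-1,\ d-1$ | $4d^2-4d+2$ |
| 3 | $0,\ 2,\ 1,\ 1$ | $6$ |
| 4 | $0,\ 0,\ 1$, and $1$ or $3$ | at most $10$ |

By (16), $\frac32+N\le d^2+\frac52$. Thus $N\le d^2+1$.

**Parity.** By Lemma 4, $\Sigma_i\cdot S$ is a sum of $N$ terms $\pm2$, and it does not depend on $i$. Also $S\cdot L_1$ and $S\cdot L_2$ equal $\pm2$, while $S\cdot L_3=S\cdot L_4=0$. Polarizing (4) gives
$$\Sigma_i\cdot S=\pm\Sigma_i\cdot L_1\pm\Sigma_i\cdot L_2 .$$
If $n_i\equiv d\pmod 2$, this lies in $\{0,\pm2d\}$. Otherwise it lies in $\{\pm2,\pm2d\}$. Both cases occur, so $\Sigma_i\cdot S=\pm2d$.

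Hence $N\equiv d\equiv d^2\pmod2$, and therefore $\#\mathcal U\le N\le d^2$. ∎

**Remark.** The last computation says that the signed count of points of $C$ on $S$ is $\pm d$. This agrees with the Leray–Schauder degree of (MF) found in [CCL]. For $d=1$, Theorem 2 recovers the uniqueness theorem of [LW2].
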